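\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Lb}{\overline\Lambda}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\len}{len}

\begin{document}
\title{\bf Scaling limit for first passage percolation on the sign clusters of the two-dimensional Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The sign clusters of the Gaussian free field on the metric graph of $\Z^2$ are known to converge, as sets, to the closed clusters of the critical Brownian loop soup. We prove that they converge as metric spaces, and we identify the limit. The rescaled chemical distance converges to the $\ell_1$-length of the shortest curve in the limiting cluster. In particular, any two points of such a cluster are joined inside it by a rectifiable curve.

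More generally, for i.i.d.\ edge weights bounded away from zero and infinity, the first passage metric on the clusters converges, and the limit measures curves in the time-constant norm of the weights. Thus the metric of this conformally invariant critical model is \emph{not} universal, and a single norm accounts for all of its dependence on the weights.
\end{abstract}

\section{Introduction}

Let $\mathbb L\subset\mathbb R^2$ be the metric graph of $\Z^2$, that is, the union of its closed unit edges. For $N$ a power of two, let $\varphi$ be the Gaussian free field (GFF) on $\La_N=\mathbb L\cap(-N,N)^2$ with zero boundary values. It is obtained from the discrete GFF by inserting Brownian bridges along the edges. Its \emph{clusters} $K_{N,1},K_{N,2},\ldots$ are the components of $\{\varphi\ne0\}$, in decreasing order of Euclidean diameter. Give the edges i.i.d.\ weights $\tau_e\in[1,A]$, independent of $\varphi$. For $O\subset\mathbb L$, the first passage percolation (FPP) distance in $O$ is
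\[
T_O(u,v)=\inf_P\int_P\tau ,
\]
where $P$ ranges over paths in $O$ from $u$ to $v$. For $\tau\equiv1$ this is the \emph{chemical distance} $d_O$. We drop the subscript when $O=\{\varphi\neq0\}$. By the shape theorem \cite{ADH}, there is a norm $\mu$ with $\E|T_{\mathbb L}(0,x)-\mu(x)|=o(|x|)$. If $\tau\equiv1$, then $\mu$ is the $\ell_1$-norm.

Two basic questions about a metric built from a log-correlated field are whether it has a scaling limit, and which microscopic details the limit remembers. Ding and Zhang \cite{DZ} showed that, for exponential weights, even the distance exponent is not universal among log-correlated fields. Their proof goes through the length of paths in level sets. For the exponential of the mollified GFF, the scaling limit has since been constructed \cite{DDDF,GM}. Here we answer both questions for the metric of the level sets themselves, at level zero.

This is a critical percolation model. Lupu \cite{Lu16} identified the $K_{N,i}$ with the clusters of a loop soup of intensity $1/2$. Building on \cite{SW,Lu19,ALS20}, Aru, Lupu and Sep\'ulveda \cite{ALS23} proved that the sets $K_{N,i}/N$ converge to the closures $K_i$ of the clusters of the critical Brownian loop soup in $(-1,1)^2$. These are conformally invariant sets of zero area, and the outermost ones are bounded by CLE$_4$ loops. For the limit of the clusters in dimensions three to five, see \cite{CD}.

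Much less is known about distances. Ding and Li \cite{DL} showed that with positive probability a macroscopic annulus has a crossing of length at most $Ne^{(\log N)^\alpha}$, for any $\alpha>1/2$. Ding and Wirth \cite{DW} improved this to $O(N(\log N)^{1/4})$, with high probability given connectivity, and asked whether the true order is linear. These bounds concern one shortest crossing, rather than the metric on a whole cluster. For critical Bernoulli percolation, where the distance exponent exceeds one, the scaling limit of the intrinsic metric was recently obtained in \cite{DMMY}.

\smallskip
\noindent{\bf The limiting metric.} Write $\len_\mu(\gamma)$ for the length of a curve in the norm $\mu$. For $u,v\in K_i$ put
\[
D_\mu(u,v)=\inf\{\len_\mu(\gamma):\gamma\subset K_i\text{ is a curve from $u$ to $v$}\}.
\]

\begin{theorem}\label{main}
Almost surely, $D_\mu$ is finite and continuous on $K_i\times K_i$ for every $i$. As $N\to\infty$, the closures of the sets
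\[
\big\{\big(u/N,\ v/N,\ T(u,v)/N\big):u,v\in K_{N,i}\big\}
\]
converge in law for the Hausdorff distance, jointly in $i$, to $\{(u,v,D_\mu(u,v)):u,v\in K_i\}$. In particular, the completions of $(K_{N,i},T/N)$ converge to $(K_i,D_\mu)$ in the Gromov--Hausdorff sense.
\end{theorem}

\begin{remark}
The law of the limit determines $\mu$ (Remark~\ref{norm}). For instance, the limit of the chemical distance retains the $\ell_1$-norm of the square lattice, although the clusters become conformally invariant. Since the $K_i$ are functions of the continuum GFF \cite{ALS23}, so is the limiting metric.
\end{remark}

\begin{remark}
We use the metric graph and the intensity $1/2$ in an essential way. We make no claim about sign clusters of the field on $\Z^2$ itself, or about subcritical loop soups.
\end{remark}

Compactness comes from an estimate on the shortcuts that the loop soup offers to an independent Brownian path. For a path $\gamma$ and a collection of loops $\cL$, identified with their union, set
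\[
R(\gamma;\cL)=\sup_{s\le t}\ d_{\cL\cup\gamma[s,t]}(\gamma(s),\gamma(t)).
\]
Let $R_n$ be this quantity for the loop soup in $\La_n$ and an independent Brownian motion on $\mathbb L$, run from $0$ until it exits $\La_n$.

\begin{theorem}\label{walk}
For every $q\geq1$ there is $C_q$ such that $\|R_n\|_q\le C_qn$ for all integers $n\ge1$.
\end{theorem}

\begin{theorem}\label{diam}
For every $q\ge1$, we have $\big\|\sup_i\sup_{u,v\in K_{N,i}}d(u,v)\big\|_q\le C_qN$.
\end{theorem}

\begin{remark}
Several ideas are borrowed. Exploring chemical balls and applying Cauchy--Schwarz to harmonic measure is the method of \cite{DW}. Bending a curve slightly at every scale goes back to Leighton and Shor \cite{LS}, and was used for the GFF by Ding and Goswami \cite{DG}. Lemma~\ref{line} is an analogue of Pemantle's theorem \cite{Pe} that the Brownian trace contains no segment. Lemma~\ref{animal} is a standard lattice animal bound, as in \cite{CGGK}.
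\end{remark}

\noindent{\bf Organization.} Theorem~\ref{walk} is proved in Section~\ref{S2} and Theorem~\ref{diam} in Section~\ref{S3}. Section~\ref{S4} identifies the limit. Its key step, Proposition~\ref{dich}, says that a typical box either has no nearly straight crossing or can be crossed at nearly the speed of the full lattice.

\smallskip
\noindent{\bf Notation convention.} We write $|\cdot|$ for the $\ell_\infty$-norm, and unqualified distances and diameters refer to it. Put $\La(x,r)=\{z\in\mathbb L:|z-x|<r\}$ and $\Lb(x,r)=\{z\in\mathbb L:|z-x|\le r\}$. Once a scale $r$ is fixed, $B_y=y+[0,r)^2$ is the \emph{cell} of $y\in r\Z^2$. For a domain $U\subset\mathbb L$, we denote by $G_U$, $\varphi^U$ and $\cL_U$ the Green function for unit conductances, the zero boundary GFF and the loop soup of intensity $1/2$. Brownian motion on $\mathbb L$ is denoted by $S$. A circuit is a simple closed lattice path. Constants $c,C$ may depend on $A$ and on the order $q$ of a moment.

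\section{Shortcuts along a Brownian path}\label{S2}

We begin with the idea of the proof of Theorem~\ref{walk}. Let $Z$ be the best constant in the theorem up to a given scale. We aim to show $Z\le C+Z/2$.

Cut $\La_n$ into cells of side $r\approx\delta n$, and grow a chemical ball from the end of the Brownian path. Suppose that, when the ball approaches a cell, the conditional mean of the field there is $H$ and the harmonic measure of the cell is $p$. The chance that the cell contributes to the distance is proportional to $pH$. If $H$ is large, the cell can be bypassed along a path of length $O(r)$ which needs only a few repairs, and only the repairs involve $Z$. This compensates for the factor $H$, so the terms involving $Z$ add up to about $Zr\sum p$. Finally, $\sum p^2$ is bounded and the cluster approaches only $o(\delta^{-2})$ cells. Hence $r\sum p$ is much smaller than $n$.

\subsection{Preliminary lemmas}

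We use the Harnack inequality, the Beurling estimate and Green function asymptotics \cite{LL} without further reference. We also use the following results, in which $U\subset\mathbb L$ is bounded and open with finite boundary.

\begin{itemize}
\item[(F1)] \cite{Lu16}, \cite[Section 2]{ALS20}. Let $u\ge0$ be harmonic in $U$. Add to $\cL_U$ an independent Poisson process of boundary-to-boundary excursions, whose intensity from $x$ to $y$ is $\frac12u(x)u(y)$ times the excursion measure. There is a coupling in which the total occupation field is $\frac12(u+\varphi^U)^2$, and the clusters of trajectories are the components of $\{u+\varphi^U\ne0\}$. Clusters containing an excursion are positive. The others have independent fair signs.

\item[(F2)] Dynkin's isomorphism \cite{MR}. Let $\ell_t^y$ be the local time of $S$ killed on leaving $U$, normalized by $\E_x\ell^y_\infty=G_U(x,y)$. Let $\nu_{x,y}=\E_x\int\one_{\{S[0,t]\in\,\cdot\,\}}\,d\ell^y_t$, and write $\ell^\omega$ for the local time field of a path $\omega$. Then, for $\varphi=\varphi^U$,
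\[
\E\big[\varphi_x\varphi_yF(\varphi^2/2)\big]=\int\E F(\varphi^2/2+\ell^\omega)\,\nu_{x,y}(d\omega).
\]
By (F1), the factor $\varphi_x\varphi_y$ can be replaced by $|\varphi_x\varphi_y|\one_{\{x\leftrightarrow y\}}$, where $x\leftrightarrow y$ means that $x,y$ are in the same cluster.

\item[(F3)] \cite{Lu16}, \cite[Section 2]{DW}. Let $K$ be the closure of a chemical ball around a vertex, whose radius is a possibly infinite stopping time. Given $K$ and the field on it, the field elsewhere is its harmonic extension plus a GFF in $U\setminus K$.

\item[(F4)] \cite[Theorems 1--3]{ALS23}. The closures of $K_{N,i}/N$ converge to $K_i$ in law for the Hausdorff distance, jointly in $i$. The $K_i$ are pairwise disjoint compact subsets of $(-1,1)^2$, and their diameters tend to zero.
\end{itemize}

The quantity $R(\gamma;\cL)$ bounds the chemical diameter of $\gamma$ in $\cL\cup\gamma$. It cannot increase when we pass to a subpath or add loops. It is subadditive under concatenation and invariant under reversal. Let $\Delta_n\le R_n$ be the chemical distance between the endpoints of the path defining $R_n$, and put
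\[
Z_q(N)=\max_{n\le N}\|R_n\|_q/n .
\]
This is finite and at least one, since $n\le\Delta_n\le R_n\le Cn^2$.

A \emph{piece of radius $\rho$} is a Brownian path run from a vertex $x$ until it exits $\La(x,\rho)$. Its $R$ and $\Delta$ are computed with the loops in $\La(x,\rho)$. If $\rho$ is the distance from $x$ to the boundary of a larger box, the piece exits that box with probability at least $1/4$.

\begin{lemma}\label{harm}
Let $h$ be a centered Gaussian function which is harmonic and has variance at most $s$ in $\La(v,6\rho)$. Then $\P(\sup_{\Lb(v,4\rho)}|h|>t)\le2e^{-ct^2/s}$.
\end{lemma}
\begin{proof}
Averaging the Poisson formula over concentric squares bounds the supremum by $C$ times the average of $|h|$ over the vertices of $\La(v,6\rho)$. Now use Jensen's inequality.
\end{proof}

For a function $\psi$, consider the circuits in $\{\psi>0\}\cap\La(v,2\rho)$ that surround $\Lb(v,\rho)$. Let $X(v,\rho;\psi)$ be their least chemical diameter, measured in $\{\psi>0\}\cap\La(v,4\rho)$. It is infinite if there is no such circuit, and it is decreasing in $\psi$.

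\begin{lemma}\label{circuit}
Let $\rho\ge2$, $s\ge1$ and $U\supset\La(v,8\rho)$. Suppose $G_U(x,x)-G_{\La(v,8\rho)}(x,x)\le s$ on $\La(v,6\rho)$. For $a,t>0$ and $Z\ge Z_4(3\rho)$,
\[
\P\big(X(v,\rho;a+\varphi^U)>tZ\rho\big)\le Ce^{-ca^2/s}+Ct^{-4}.
\]
\end{lemma}
\begin{proof}
By the Markov property and Lemma~\ref{harm}, it suffices to treat $a/2+\varphi^{\La(v,8\rho)}$. In (F1), the number of excursions hitting $\Lb(v,\rho)$ is Poisson with mean at least $ca^2$. From its hitting point, each runs a piece of radius $3\rho$, and this piece contains a suitable circuit with probability at least $c$. So some piece succeeds, except with probability $e^{-ca^2}$. In a uniformly random order, the first successful piece is independent of the loops and has bounded density with respect to an unconditioned piece. Apply Markov's inequality to its $R$.
\end{proof}

\begin{lemma}\label{moments}
For $q\ge4$, we have $Z_q(N)\le C\max_{n\le N}\E\Delta_n/n$.
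\end{lemma}
\begin{proof}
Call the maximum $Y$, so that $Y\geq 1$. Fix a small $\delta$. We may assume $2/\delta\le n\le N$. Put $\rho=\lfloor\delta n\rfloor$, and cut the path into successive pieces whose radius is the smaller of $\rho$ and the distance to $\partial\La_n$. Write $R^i,\Delta^i$ for the quantities of the $i$-th piece. Then
\[
R_n\le\sum_i\Delta^i+2\max_iR^i .
\]
Let $n_B$ count the pieces starting in a cell $B$ of side $\rho$. From any starting point, the expected time spent within $\rho$ of $B$ is at most $C\rho^2\log(1/\delta)$. The expected number of pieces of radius less than $\rho$ is at most $4$. So $\E n_B\le C\log(1/\delta)$, and the Markov property gives $\P(n_B>m)\le2e^{-cm/\log(1/\delta)}$. Let $W_B$ be the sum of $R^i$ over these pieces. Then $\|W_B\|_q\le Z_q(N)\rho\sum_{m\geq1}\P(n_B\ge m)^{1/q}$, whence
\[
\Sigma:=\Big(\sum_B\E W_B^q\Big)^{1/q}\le C\delta^{1-2/q}\log(1/\delta)\,Z_q(N)\,n .
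\]
We use twice the inequality $\E(\sum X_i)^q\le C\E(\sum\E[X_i|\mathcal F_{i-1}])^q+C\sum\E X_i^q$ for nonnegative adapted variables \cite{Bu}. Given $S$, the cells split into nine classes in each of which the contributions are independent. So $\|\sum\Delta^i\|_q\le C\|\sum\E[\Delta^i|S]\|_q+C\Sigma$. Next, $\E[\Delta^i|S]$ depends only on the $i$-th piece, and its mean given the earlier pieces is at most $Y\rho$. So $\|\sum\E[\Delta^i|S]\|_q\le C_\delta Yn+C\Sigma$. Also $\|\max R^i\|_q\le\Sigma$. For small $\delta$ we obtain $Z_q(N)\le C_\delta Y+Z_q(N)/2$.
\end{proof}

Let $200r\le\eta n$. Call $y\in r\Z^2\cap\La_n$ a \emph{bulk} site if it is at distance at least $\eta n/2$ from both $0$ and $\partial\La_n$.

\begin{lemma}\label{square}
Let $v_0,v_1,\ldots$ be distinct vertices of $\La_n$. Suppose $v_0$ is adjacent to $\partial\La_n$, and every other $v_i$ is adjacent to an earlier one. For some bulk sites $y$, let $F_y=\{v_0,\dots,v_{i(y)}\}$ meet $\Lb(y,20r)$ but not $\La(y,20r)$. Let $p_y$ be the probability that $S$, started from $0$, hits $B_y$ before $F_y\cup\partial\La_n$. Then $\sum_yp_y^2\le C_\eta$.
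\end{lemma}
\begin{proof}
Let $U_i=\La_n\setminus\{v_0,\dots,v_{i-1}\}$, and let $h_i(x)$ be the probability of hitting $v_i$ from $x$ before leaving $U_i$. Write $G_{\La_n}(x,x)$ as a sum over lattice walks. The walks whose least visited index is $i$ contribute $h_i(x)^2G_{U_i}(v_i,v_i)$. Here $\frac14\le G_{U_i}(v_i,v_i)\le1$, because $v_i$ has a neighbor outside $U_i$. Hence
\[
\sum_{i:\,|v_i|\ge\eta n/4}h_i(0)^2\le4\big(G_{\La_n}(0,0)-G_{\La(0,\eta n/4)}(0,0)\big)\le C_\eta .
\]
Let $I_y=\{i\le i(y):v_i\in\La(y,40r)\}$. The set $F_y$ crosses the annulus $\La(y,40r)\setminus\La(y,20r)$, so the walks meeting it contribute at least $c$ to $G_{\La(y,40r)}(y,y)$. Thus $\sum_{I_y}h_i(y)^2\ge c$. For $i\in I_y$, Harnack's inequality gives $h_i(0)\ge p_y\inf_{B_y}h_i\ge cp_yh_i(y)$. Therefore $p_y^2\le C\sum_{I_y}h_i(0)^2$. Each index belongs to at most $C$ of the sets $I_y$.
\end{proof}

\subsection{The highways}

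When the mean of the field is large, we build an almost optimal path in any direction. A straight path would not do, since the averages of the field around its points eventually become negative. We bend it by an angle of order $j^{-2/3}$ at the $j$-th scale. The cost in length is of order $\sum j^{-4/3}<\infty$. The gain in height after $j$ scales is about $j^{2/3}$, which beats the fluctuation $j^{1/2}$.

\begin{prop}\label{highway}
Fix $\theta\in(0,1/10]$ and $C_0$. Let $r$ be a large power of two, and let $U\supset\La_{16r}$ satisfy
\begin{equation}\label{var}
G_U(x,x)\le\tfrac1{2\pi}\log r+C_0\qquad\text{on }\La_{16r}.
\end{equation}
Let $a\ge1$ and $w,w'\in[-3r,3r]^2$. Let $O$ be the part of $\{a+\varphi^U>0\}$ within $\theta r$ of the segment $[w,w']$. With probability at least $1-Ca^{-2}$, the set $O$ contains a path from $\Lb(w,\theta r)$ to $\Lb(w',\theta r)$ whose $T_O$-diameter is at most
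\[
\mu(w-w')+\theta r+W+W' .
\]
Here $W,W'\ge0$, $\E W\le CZ_4(r)\,r\,a^{-2}$, and $\E W'=o(r)$ uniformly as $r\to\infty$. If $\tau\equiv1$ then $W'=0$. The constants may depend on $\theta$ and $C_0$.
\end{prop}

\begin{proof}
Write $\varphi=\varphi^U$ and $Z=Z_4(r)$. After exchanging the coordinates if necessary, the segment lies on the graph of an affine function $g_0$ with $|g_0'|\le1$, and $w_1\le w_1'$. For a small constant $\beta=\beta(\theta,A)$, put
\[
L_j=8r\cdot64^{1-j},\qquad\rho_j=\beta j^{-2/3}L_j .
\]
Let $r_j$ be the largest power of two not exceeding $\rho_j/(400j)$. Let $J$ be the last $j$ with $r_j\ge2j^3$. Then $J\asymp\log r$ and $r_J\le CJ^3$.

\emph{Step 1: the curve.} Divide $[-4r,4r]$ into \emph{level-$j$ intervals} of length $L_j$. For such an interval $I$, let $t_I$ be the symmetric tent function of height one on $I$, and let $b_I=(2t_I-1)^+$. Fix an odd Lipschitz function $\chi$, supported in $[-3,3]$ and equal to $1$ on $[1/4,2]$. Given $g_{j-1}$, define
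\[
f_I(v)=b_I(v_1)\,\chi\Big(\frac{v_2-g_{j-1}(v_1)}{\rho_j}\Big)
\]
at vertices, and extend it linearly along edges. With $\cE$ the discrete Dirichlet form, set
\[
\xi_I=\frac{\cE(\varphi,f_I)}{\cE(f_I,f_I)^{1/2}},\qquad\e_I=\operatorname{sign}\xi_I,\qquad g_j=g_{j-1}+\rho_j\sum_{I\text{ of level }j}\e_It_I .
\]
We have $|g_j'|\le2j$, and $|g_k-g_j|\le\rho_j/63$ for $k\ge j$. The functions $t_I'$ are orthogonal, so by Cauchy--Schwarz
\begin{equation}\label{tv}
\int|g_J'-g_0'|\le8r\Big(\sum_j4\beta^2j^{-4/3}\Big)^{1/2}\le32\beta r .
\end{equation}
If $s_I$ is the slope of $g_{j-1}$ on $I$, then
\begin{equation}\label{energy}
\cE(f_I,f_I)\le C(1+s_I^2)L_j/\rho_j\le Cj^{2/3}(1+s_I^2).
\end{equation}

\emph{Step 2: the field seen from the curve.} Let $\cT_j(\alpha)=\{v:|v_2-g_j(v_1)|\le\alpha\rho_j\}$. The tubes $\cT_j(1/4)$ decrease with $j$. For $I$ of level $j$, the choice of $\chi$ gives
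\begin{equation}\label{flat}
f_I(v)=\e_Ib_I(v_1)\qquad\text{at the vertices of }\cT_j(1/4).
\end{equation}
Suppose $I'$ has a higher level and $f_{I'}(v)\ne0$. Then $v$ and its neighbors lie in $\cT_j(1/4)$, and $v_1$ is not one of the (integer) breakpoints of $b_I$. So $f_I$ is harmonic at $v$, and $\cE(f_I,f_{I'})=0$. Functions of the same level have separated supports. Hence all the $f_I$ are orthogonal, and this is true for every deterministic choice of the signs.

For such a choice, the corresponding $\xi_I$ are independent standard Gaussians. The event that the construction produces these signs says exactly that the $\xi_I$ have these signs. It follows that the $\e_I$ are independent and fair. Fix $j$, take further independent fair signs $\e_I'$, and put
\[
\varphi'=\varphi-\sum_{I\text{ of level}\le j}(1-\e'_I)\,\xi_I\,f_I/\cE(f_I,f_I)^{1/2}.
\]
Given the $\e_I$ of level at most $j$, the variables $\e_I'\xi_I$ are independent standard Gaussians, independent of the orthogonal part of the field. Thus \emph{$\varphi'$ is a GFF independent of $g_1,\dots,g_j$}. By \eqref{flat}, on every edge contained in $\cT_j(1/4)$,
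\begin{equation}\label{drift}
\varphi(v)=\varphi'(v)+\Phi_j(v_1),\qquad\Phi_j=\sum_{I\text{ of level}\le j}\frac{(1-\e_I')|\xi_I|\,b_I}{\cE(f_I,f_I)^{1/2}}\ge0 .
\end{equation}

Choose $s$ uniformly in $r_j\Z\cap[-4r,4r)$, and consider the $j$ half-open intervals $I\ni s$ of level at most $j$. For each of them, consider the event that $s$ lies in the middle quarter of $I$, that $\e_I'=-1$, and that $|\xi_I|\ge1$. These events are independent and have the same positive probability. On each of them, $b_I\ge1/4$ on $[s-4r_j,s+4r_j]$. Given $s$, the slopes $s_I$ form a martingale with increments $\pm2\beta i^{-2/3}$. So they are all at most $j^{1/20}$ in absolute value, except with probability $Ce^{-cj^{1/10}}$. Using \eqref{energy} and $1-\frac13-\frac1{20}>\frac35$, we get
\begin{equation}\label{drifttail}
\P\Big(\min_{[s-4r_j,s+4r_j]}\Phi_j<j^{3/5}\Big)\le Ce^{-cj^{1/10}} .
\end{equation}

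\emph{Step 3: bad sites.} A \emph{level-$j$ site} is a point $v\in r_j\Z^2\cap\cT_j(1/8)$ with $v_1\in[-4r,4r)$. There are at most $Cj$ in each column, and each satisfies $\Lb(v,4r_j)\subset\cT_j(1/4)$. Call $v$ \emph{bad} if
\[
X(v,r_j;a+\varphi)>(a+j)^{10}Zr_j .
\]
At level $J$, also call $v$ bad if $a+\varphi$ is not positive throughout $\Lb(v,r_J)$. Let $N_j$ be the number of bad level-$j$ sites.

By \eqref{drift}, we can apply Lemma~\ref{circuit} to $m+\varphi'$, with variance parameter $Cj$. We take $m=a$ if $j\le a$. If $j>a$, we take $m=j^{3/5}$ and use \eqref{drifttail}. In both cases $m^2/j\ge c(a+j)^{1/5}$. The extra condition at level $J$ fails for $m+\varphi'$ with probability at most $Cr_J^2e^{-cm^2/J}$. Therefore
\begin{equation}\label{badcount}
\E N_j\le Cj(r/r_j)(a+j)^{-40}.
\end{equation}
In particular, $N_1=0$ with probability at least $1-Ca^{-2}$. We work on this event.

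\emph{Step 4: the path and its repair.} Let $x_i=(s_i,\lfloor g_J(s_i)\rfloor)$, where $s_i$ runs through the multiples of $J$ in $[w_1-J,w_1'+J]$. Join consecutive $x_i$ by $T_{\mathbb L}$-geodesics, and call the resulting path $\Gamma$. Each geodesic has length at most $CJ^2$, so $\Gamma\subset\cT_J(1/100)$ for large $r$. By \eqref{tv}, the total weight of $\Gamma$ is at most $\mu(w-w')+\theta r+W'$, where
\[
W'=\sum_i\big(T_{\mathbb L}(x_i,x_{i+1})-\mu(x_{i+1}-x_i)\big)^+ .
\]
The $x_i$ are independent of $\tau$, and $J\to\infty$. Hence $\E W'=o(r)$.

Let $e$ be an edge of $\Gamma$ on which $a+\varphi$ is not everywhere positive. For each $j$, take a closed cell of $r_j\Z^2$ containing $e$. Its lower left corner $v_j$ is a level-$j$ site. The site $v_J$ is bad and $v_1$ is not. Take the last $j$ for which $v_j$ is not bad, and select a circuit attaining $X(v_j,r_j;a+\varphi)$, always the same one for a given site. It surrounds $e$. At most $CN_{j+1}$ circuits of level $j$ are selected, so their $T_O$-diameters sum to at most
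\[
W:=C\sum_{j<J}(a+j)^{10}Zr_jN_{j+1}.
\]
By \eqref{badcount}, $\E W\le CZra^{-2}$.

Keep the selected circuits whose enclosed regions are maximal, together with the edges of $\Gamma$ that are not inside them. Two maximal closed regions that meet have intersecting boundaries. So, following $\Gamma$, we see that this set is connected. For small $\beta$ it lies in $O$ and comes within $\theta r$ of both $w$ and $w'$. Any two of its points are joined by a chain using each edge and each circuit at most once. This gives the bound on the diameter.
\end{proof}

Apply the proposition with $\tau\equiv1$ and $\theta=1/10$ to the four segments $\{\pm2r\}\times[-3r,3r]$ and $[-3r,3r]\times\{\pm2r\}$. This gives the following.

\begin{cor}\label{ring}
Assume \eqref{var}, with $r$ a large power of two and $a\geq 1$. With probability at least $1-Ca^{-2}$, the set $\{a+\varphi^U>0\}\cap\La_{4r}$ contains a circuit surrounding $\Lb(0,r)$ whose chemical diameter in that set is at most $25r+W$. Here $\E W\le CZ_4(r)ra^{-2}$.
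\end{cor}

\subsection{Proof of Theorem~\ref{walk}}

Fix $N$, and let $Z=Z_4(N)$. Let $\eta$ be small, $\delta$ much smaller, and $n_0(\delta)\le n\le N$. We will prove
\begin{equation}\label{contract}
\E\Delta_n\le Cn/\delta+Zn\Big(C\eta\log(1/\eta)+C_\eta(\log(1/\delta))^{-1/4}\Big).
\end{equation}
Choosing $\eta$ and then $\delta$, Lemma~\ref{moments} gives $Z\le C+Z/2$. So $Z_4$ is bounded, and by the same lemma so is every $Z_q$.

Let $r$ be the power of two in $(\delta n/2,\delta n]$, and write $G=G_{\La_n}$.

\emph{Step 1: dividing the distance among the cells.} Let $o$ be the last vertex of $\La_n$ visited by $S$, and stop $S$ at its last visit to $o$. This removes a pendant edge, which affects no distance between vertices of $\La_n$. Given $o$, the path has law $\nu_{0,o}/G(0,o)$.

Let $\ell$ be the occupation field of the loops and this path. Almost surely their union is $\{\ell>0\}$, since the finitely many extreme points of the range of the path are covered by loops. In this proof, $d$ denotes distance in $\{\ell>0\}$. Let $A_k=A_k(\ell)$ be the closure of $\{x:d(o,x)\le k\}$. For an integer $0\le k<d(o,0)$, let $x_k$ be the first point of $A_k$ hit by $S$. Since $\ell(x_k)>0$, we have $d(o,x_k)=k$, so $x_k$ is a vertex. Thus
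\[
\Delta_n\le1+\sum_{y\in r\Z^2}Y_y,\qquad Y_y=\#\{k:x_k\in B_y\}.
\]

A piece of $S$ contains at most $R+1$ of the points $x_k$. The visits of $S$ to vertices within $\eta n$ of $0$ are covered by pieces of radius $\lceil\eta n\rceil$, whose expected number is at most $C\log(1/\eta)$. The visits within $\eta n$ of $\partial\La_n$ are covered by pieces whose radius is the distance to $\partial\La_n$, and their expected number is at most $4$. So the sites outside the bulk contribute at most $CZn\eta\log(1/\eta)$ to \eqref{contract}. From now on we condition on $o$, and write $\E^o$ for the conditional expectation.

\emph{Step 2: a stopped isomorphism.} Fix a bulk site $y$, and let $\sigma=\sigma_y$ be the first $k$ such that $A_k$ meets $\Lb(y,20r)$. We have $Y_y=0$ outside the event $E=\{\sigma<\infty,\ 0\notin A_\sigma\}$. On $E$, split $S$ at its first visit to $A_\sigma$ into $S'$ and $S''$. Let $\ell''$ be the occupation field of the loops and $S''$. We claim that, for $F\ge0$,
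\begin{equation}\label{stopped}
G(0,o)\,\E^o\big[F(\ell'',S');E\big]=2\,\E\Big[\varphi_o^+\,\one_E\;\E_0\big[\varphi(S_\zeta)F(\varphi^2/2,S[0,\zeta])\big]\Big].
\end{equation}
On the right, $\varphi$ is a GFF in $\La_n$ and the balls are those of $\varphi^2$. The path $S$ is an independent Brownian motion, and $\zeta$ is its hitting time of $A_\sigma\cup\partial\La_n$.

To see this, note that if two fields agree on the $k$-th ball of one of them, their balls agree up to radius $k$. Fix $k$ and a vertex $x$, and split the path at its first visit to $x$. If the first part meets $A_k(\ell)$ or $A_k(\ell'')$ only at its endpoint, its local time vanishes on that ball. So the event $\{\sigma=k,\ x_k=x\}$ is the same for $\ell$ and for $\ell''$. Under $\nu_{0,o}$, the first part is Brownian motion stopped at $x$, and the second has measure $\nu_{x,o}$. Apply (F2) to the second part, and sum over $x$ and $k$. The field vanishes at all other possible values of $S_\zeta$. The symmetry $\varphi\mapsto-\varphi$ then gives \eqref{stopped}.

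\emph{Step 3: one cell.} The count $Y_y$ is a function of $(\ell'',S')$, and we bound it in two ways. First, cover the visits of $S'$ to vertices of $B_y$ by successive pieces of radius $r$. Then $Y_y\le\sum_i(R^i+1)$, where $R^i$ is computed with $\{\ell''>0\}$ in place of the loops.

Second, suppose $\{\ell''>0\}$ contains a circuit $\cC\subset\La(y,4r)$ around $B_y$, and $x_k\in B_y$. A geodesic from $o$ to $x_k$ crosses $\cC$, so $k\ge\min_\cC d(o,\cdot)$. The path $S$ crosses $\cC$ before hitting $A_k$, so $k\le\max_\cC d(o,\cdot)$. Thus $Y_y$ is at most one plus the chemical diameter of $\cC$.

Now work on the right side of \eqref{stopped}, and condition on the field on $A_\sigma$. By (F3), $\varphi=u+\varphi^U$, where $U=\La_n\setminus A_\sigma\supset\La(y,20r)$ and $u\ge0$ is harmonic. Let $H=u(y)$, so that $cH\le u\le CH$ on $\La(y,16r)$. The set $A_\sigma$ joins $\Lb(y,20r)$ to $o$. So \eqref{var} holds around $y$ with an absolute $C_0$, and the expected time spent in $\La(y,3r)$ before $\zeta$ is at most $Cr^2$, from any starting point.

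Order the vertices of the cluster of $o$ by chemical distance from $o$. Define $p_y$ as in Lemma~\ref{square}, with $F_y$ the vertex set of $A_\sigma$. Then the probability of hitting $B_y$ before $\zeta$ and the expected number of pieces are both at most $Cp_y$. From any point of $\La(y,3r)$, the weight $\varphi(S_\zeta)$ has mean at most $CH$.

Use the second bound when Corollary~\ref{ring} succeeds with $a=cH\geq1$, and the first bound otherwise. By (F1), $\{\varphi\ne0\}$ contains a loop soup in $U$, so each piece has $\|R^i\|_4\le Zr$. By H\"older's inequality, the conditional mean of $\varphi(S_\zeta)(Y_y-26r)^+$ is at most
\[
Cp_yH\cdot Zr\min(1,H^{-3/2})\le CZrp_y .
\]
Let $m$ be the number of bulk sites with $\sigma_y<\infty$. Lemma~\ref{square} and Cauchy--Schwarz give
\begin{equation}\label{sumY}
\E^o\sum_{y\text{ bulk}}Y_y\le Cn/\delta+C_\eta Zr\,\E\big[\varphi_o^+\sqrt m\,\big]/G(0,o).
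\end{equation}

\emph{Step 4: few cells are approached.} Let $K$ be the closed cluster of $o$. For $w$ a bulk site or the origin, put $V_w=G_{\La_n\setminus\{o\}}(w,w)-G_{\La_n\setminus K}(w,w)$. Condition on $\varphi_o>0$. Then $\varphi_w$ has mean $M=\varphi_oG(o,w)/G(o,o)$. Given also the field on $K$, it is Gaussian with nonnegative mean, and its variance is smaller by $V_w$. Computing the mean of $e^{-\lambda\varphi_w}$ in these two ways gives, for $\lambda>0$,
\[
\E[e^{-\lambda^2V_w/2}\mid\varphi_o]\ge e^{-\lambda M}.
\]
With $\lambda=s^{-1/2}$, we get $\P(V_w\ge s\mid\varphi_o)\le CM/\sqrt s$. By Harnack's inequality,
\[
\E[\varphi_o^+;V_w\ge s]\le C_\eta G(0,o)/\sqrt s .
\]
If $\sigma_y<\infty$, then $V_y\ge\frac1{2\pi}\log(1/\delta)-C_\eta$ by \eqref{var}. Also $V_0\ge c_\eta$, since $K$ reaches depth $\eta n/4$. Hence
\[
\E[\varphi_o^+\sqrt m\,]\le\E[\varphi_o^+;m\ge1]^{1/2}\,\E[\varphi_o^+m]^{1/2}\le C_\eta G(0,o)\,\delta^{-1}(\log(1/\delta))^{-1/4}.
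\]
Together with \eqref{sumY} and Step 1, this proves \eqref{contract}. \qed

\section{Chemical diameters of the clusters}\label{S3}

We now pass from a single path to all points of all clusters. The key step is to bound the distance between large loops in the same cluster.

\subsection{Preliminary lemmas}

Run $S$ from any point until it exits $\La_r$. Cut it into pieces whose radius is the distance to the boundary. Their number has a geometric tail, so Theorem~\ref{walk} gives $\|R(S;\cL_{\La_r})\|_q\le Cr$. By (F2), for the GFF in $\La_r$ and any vertex $x$,
\begin{equation}\label{twopoint}
\sum_y\E\big[|\varphi_x\varphi_y|\,d(x,y)^q;\,x\leftrightarrow y\big]\le\E_x\Big[R(S;\cL_{\La_r})^q\sum_y\ell^y_\infty\Big]\le Cr^{q+2}.
\end{equation}

\begin{lemma}\label{small}
There is $\rho_*$ such that the following holds for $\rho\ge\rho_*$ and $\lambda\ge2$, in any domain. The probability that loops of diameter at most $\rho$ connect $\Lb(x,\rho)$ to the complement of $\La(x,\lambda\rho)$ is at most $Ce^{-c\lambda}$.
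\end{lemma}
\begin{proof}
Suppose loops of diameter at most $\e r$ connect $\Lb(0,r/2)$ to the complement of $\La_r$. Then some cluster of $\cL_{\La_r}$ of diameter at least $r/4$ comes within $\e r$ of $\partial\La_r$. By (F4), this has arbitrarily small probability if $\e$ is small and $r$ is a large power of two. The translates of the connection event by $(r/2)\Z^2$ are finitely dependent. Fix such an $\e$, take $\rho\le\e r<2\rho$, and apply a Peierls argument.
\end{proof}

\begin{lemma}\label{mass}
There are $\kappa,c>0$ such that the following holds for the GFF in $\La_s$, with $s$ large. For every deterministic path $\gamma$ from $0$ to $\partial\La_s$,
\[
\P\Big(\sum_{x\in\Z^2:\,d(x,\gamma)\le\kappa s}|\varphi_x|\ge cs^2\Big)\ge c .
\]
\end{lemma}
\begin{proof}
Let $M=\sum_x\varphi_x\one_{\{d(x,\gamma)\le\kappa s\}}$. Choose a vertex $y_k\in\gamma$ with $|y_k|=k$ for each $k\le s/2$, and let $\bar\varphi$ be the average of the $\varphi_{y_k}$. Then $\E\bar\varphi^2\le C$. The indicators in $M$ depend only on $|\varphi|$. So \eqref{twopoint} gives
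\[
\E M\varphi_{y_k}\ge\sum_xG_{\La_s}(x,y_k)-Cs^2/\kappa\ge cs^2
\]
for large $\kappa$. Hence $\E M^2\ge cs^4$. Given $|\varphi|$, both $M$ and $\sum_x\varphi_x$ are linear combinations of the cluster signs with nonnegative coefficients, and those of $M$ are smaller. Thus $\E M^4\le\E(\sum_x\varphi_x)^4\le Cs^8$. The Paley--Zygmund inequality finishes the proof.
\end{proof}

\begin{lemma}\label{large}
Let $\lambda\geq1$ and $\rho=r/\lambda\ge\rho_*$, where $\rho_*$ is large. Let $W$ be the largest chemical distance in $\cL_{\La_r}$ between two points of the same cluster which lie on loops of diameter at least $\rho$. Then $\|W\|_q\le C\lambda^5r$.
\end{lemma}
\begin{proof}
Call these loops \emph{large}. The loop measure is the integral, against $dx\,dt/t$, of the unnormalized killed bridge measures from $x$ to $x$ of duration $t$. Each half of such a bridge, read from $x$, has density at most $C/t$ with respect to Brownian motion. In a large loop, one half travels distance $\rho/2$. For Brownian motion this has probability at most $C(t/\rho^2)^4$. Applying Cauchy--Schwarz for each $t$, and then the Mecke formula, we get for $q\ge0$
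\begin{equation}\label{loops}
\E\sum_{\gamma\text{ large}}R(\gamma;\cL_{\La_r}\setminus\{\gamma\})^q\le Cr^{q+2}\int_0^\infty\min(1,t^2\rho^{-4})\frac{dt}{t^2}\le C\lambda^2r^q .
\end{equation}
The same argument bounds by $C\lambda^2e^{-cn}$ the expected number of large loops staying within $10\rho/n$ of $\partial\La_r$.

Let $C\le t\le\rho$, $n=\lfloor t^{1/4}\rfloor$ and $s=\lfloor\rho/n^2\rfloor$. Every other large loop passes through the centers of $n$ disjoint boxes of radius $s$ inside $\La_r$. The sum in Lemma~\ref{mass} is an increasing function of the loops in a box, and disjoint boxes contain independent soups. By the Mecke formula, outside an event of probability $C\lambda^2e^{-cn}$, every large loop $\gamma$ satisfies
\[
\sum_{x:\,d(x,\gamma)\le\kappa s}|\varphi_x|\ge cs^2 .
\]
Suppose that in addition two large loops in one cluster are at chemical distance greater than $(t+2\kappa)r$. Then $\sum_{x\leftrightarrow y}|\varphi_x\varphi_y|d(x,y)^q\ge cs^4(tr)^q$. By \eqref{twopoint}, this has probability at most $C\lambda^4t^{2-q}$. Using \eqref{loops} for distances along each loop, we obtain $\P(W>C\lambda tr)\le C\lambda^4t^{2-q}$. For $t>\rho$ this holds trivially, since $W\le Cr^2$. As $q$ is arbitrary, the lemma follows.
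\end{proof}

\subsection{Proof of Theorem~\ref{diam}}

We may assume $q\ge6$. Let $\rho_j=2N8^{-j}$, and let $J$ be the last $j$ with $\rho_j\ge\rho_*$. Let $\cL^j$ consist of the loops of diameter at most $\rho_j$, and let $b_j$ be the largest $d$-diameter of a cluster of $\cL^j$. Let $W_j$ be the largest $d$-distance between two points of one such cluster which lie on loops of $\cL^j\setminus\cL^{j+1}$. A cluster of $\cL^{j+1}$ either is a cluster of $\cL^j$ or meets one of these loops. So
\[
b_j\le2b_{j+1}+W_j .
\]
Cover $\La_N$ by $C64^j$ boxes $\Lb(x,\rho_j)$. For each box, take the least dyadic $\lambda$ such that all clusters of $\cL^j$ meeting it lie in $\La(x,\lambda\rho_j)$. These clusters then lie in a square inside $\La_N$, of radius $\min(\lambda\rho_j,N)$, which depends only on $x$ and $\lambda$. Lemmas~\ref{small} and~\ref{large} and Cauchy--Schwarz give
\[
\E W_j^q\le C64^j\sum_\lambda e^{-c\lambda}\lambda^{5q}\rho_j^q .
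\]
Hence $\|W_j\|_q\le C4^{-j}N$. Lemma~\ref{small} also gives $\|b_J\|_q\le C\log^2N$. Since $2^J\le CN^{1/3}$, we conclude that $\|b_0\|_q\le CN$. \qed

\medskip
We record one more consequence of Lemma~\ref{small}. For fixed $\alpha>0$,
\begin{equation}\label{number}
\text{the number of clusters of diameter at least $\alpha N$ has bounded moments of all orders.}
\end{equation}
Indeed, let $\lambda\le N/\rho_*$. Except with probability $C\lambda^2e^{-c\alpha\lambda}$, each such cluster contains a loop of diameter at least $N/\lambda$. The number of those loops is Poisson with mean at most $C\lambda^2$. Beyond this range of $\lambda$, use the trivial bound $CN^2$.

\section{Proof of Theorem~\ref{main}}\label{S4}

In Section~\ref{S.local} we describe the loop soup in a small box, uniformly in what happens outside. In Section~\ref{S.close} we show that nearby points of a large cluster are chemically close. The lower bound then follows by compactness. The upper bound is the main task: every rectifiable curve in $K_i$ must be followed at nearly its $\mu$-length.

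\subsection{The configuration in a box}\label{S.local}

Let $\delta$ be a small power of $1/2$ and $r=\delta N$. In this section a \emph{site} is a point $y\in r\Z^2$ with $\La(y,64r)\subset\La_N$. Let $\cL_y$ be the set of loops contained in $\La(y,32r)$. The remaining loops contain a finite number $n_y$ of \emph{strands}. A strand starts at the first visit to $\Lb(y,16r)$ after a visit to $\partial\La(y,32r)$, and ends at the next visit to $\partial\La(y,32r)$. Its \emph{core} is the part between its first and last visits to $\Lb(y,8r)$, if there are any. Let $\omega_y$ consist of $\cL_y$ and the cores. In $\Lb(y,8r)$, its union is $\{\varphi\ne0\}$.

Fix a residue class of sites modulo $128r$. Write $\P^*$ for probability conditioned on the numbers and endpoints of the strands at all these sites. By the spatial Markov property of the loop soup \cite{We}, the strands under $\P^*$ are independent Brownian motions conditioned on their exit points, and they are independent of the $\cL_y$. In particular, the $\omega_y$ are independent.

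Let $Q$ be the law of the core of an excursion from $\partial\La(y,32r)$, conditioned to have a core. The endpoints of a strand affect its core only through the laws of the first and last points of the core. By Harnack's inequality on $\partial\La(y,16r)$, they do so by bounded factors. Thus
\begin{equation}\label{core}
cQ\le\P^*(\text{a given strand has a core, and this core}\in\cdot\,)\le CQ .
\end{equation}
Under $Q$, a core is a subpath of a Brownian motion stopped on exiting the box. So $\|R(\text{core};\cL_y)\|_q\le Cr$. Moreover, by (F1),
\begin{equation}\label{model}
\begin{array}{l}
\text{in $\Lb(y,8r)$, the set $\{a+\varphi^{\La(y,32r)}\ne0\}$ has the law of the union of $\cL_y$}\\
\text{and a Poisson number, with mean of order $a^2$, of independent samples from $Q$.}
\end{array}
\end{equation}

Let $b_y$ be the largest chemical diameter of a cluster of $\cL_y$, and let $m_y$ be the number of these clusters of diameter at least $r$. Put
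\[
X_y^0=(m_y+1)b_y+\sum_{\text{cores}}\big(R(\text{core};\cL_y)+2b_y\big).
\]
Let $K$ be a cluster not contained in $\La(y,32r)$. Each point of $K\cap\Lb(y,4r)$ lies on a core, or in a cluster of $\cL_y$ that meets a core or has diameter at least $r$. Hence
\begin{equation}\label{cover}
K\cap\Lb(y,4r)\text{ is covered by sets whose $d$-diameters sum to at most }X^0_y .
\end{equation}
Let $X_y$ be the smaller of $X_y^0$ and the least chemical diameter in $\omega_y$ of a circuit in $\omega_y\cap\La(y,2r)$ surrounding $\Lb(y,r)$.

\begin{lemma}\label{tail}
For every $q$, we have $\P^*(X_y>tr)\le Ct^{-q}$, whatever the value of $n_y$. Moreover, $\max_yX_y^0\le\delta^{1/2}N$ with probability tending to one as $\delta\to0$, uniformly in large $N$.
\end{lemma}
\begin{proof}
By Theorem~\ref{diam}, \eqref{number} and \eqref{core}, every conditional $L^q$ norm of $X_y^0$ is at most $C(1+n_y)r$. This gives the first claim if $n_y\le\sqrt t$. Otherwise, except with probability $e^{-c\sqrt t}$, some core contains a suitable circuit. The first such core has law at most $CQ$, which again gives the claim.

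Let $\Pi$ be the substochastic kernel from the start of one strand to the start of the next. Its row sums are at most $1-c/\log(1/\delta)$. By Harnack's inequality, $\operatorname{tr}\Pi^k\le C(1-c/\log(1/\delta))^k$. Loops with $k$ strands have measure $k^{-1}\operatorname{tr}\Pi^k$, so $\|n_y\|_q\le C\log(1/\delta)$. A union bound over the $C\delta^{-2}$ sites gives the second claim.
\end{proof}

\subsection{Nearby points are chemically close}\label{S.close}

\begin{prop}\label{close}
For every $i$ and $\eta>0$,
\[
\lim_{\e\to0}\limsup_{N\to\infty}\P\big(\exists\,u,v\in K_{N,i}:\ |u-v|\le\e N,\ d(u,v)>\eta N\big)=0 .
\]
\end{prop}
\begin{proof}
Choose $\delta$ so that the following holds with probability close to one. All the $X_y^0$ are at most $\eta N/2$, and both the diameter of $K_{N,i}$ and its distance to $\partial\La_N$ exceed $100r$. The number of sites is now fixed, so it suffices to treat $u,v\in\Lb(y,2r)$ for one site $y$, with an arbitrarily small error probability.

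For $\e<\delta$, an \emph{$\e$-object} is a core meeting $\Lb(y,4r)$, or a cluster of $\cL_y$ of diameter at least $\e N$. Their number is tight. We claim that, if $\e'$ is small enough, the following has probability as close to one as we wish for large $N$: any two $\e$-objects that come within $3\e'N$ of each other in $\Lb(y,4r)$ intersect.

For two clusters, this is the disjointness in (F4). If one object is a core, condition on the other and use \eqref{core}. When the Brownian path first comes within $3\e'N$ of the other object in $\Lb(y,4r)$, it goes on to hit that object before moving distance $\e N/4$. By the Beurling estimate, this fails with probability at most $C(\e'/\e)^{1/2}$. The claim follows.

Apply the claim three times to get $\delta>\e_1>\e_2>\e_3>\e_4$, with $\e_{k+1}=\e_k'$. Let $u,v\in K_{N,i}\cap\Lb(y,2r)$ satisfy $|u-v|\le\e_4N$. Consider their clusters in $\cL_y$, a point on no loop of $\cL_y$ being its own cluster. For some $k\le3$, neither has diameter in $[\e_{k+1}N,\e_kN)$. So each is an $\e_k$-object, or has diameter less than $\e_{k+1}N$ and meets a core. The two resulting objects intersect. Therefore $d(u,v)\le2X_y^0\le\eta N$.
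\end{proof}

\subsection{Lower bound for Theorem~\ref{main}}

By (F4) and Skorokhod's theorem, we may assume that $K_{N,i}/N\to K_i$ almost surely for all $i$. We prove convergence in probability in this coupling. Fix $i$, and write $K_N=K_{N,i}$ and $K=K_i$.

By the shape theorem and the Lipschitz property of $T_{\mathbb L}$, we have $\sup_{u,v\in\La_N}|T_{\mathbb L}(u,v)-\mu(u-v)|/N\to0$ in probability. Passing to subsequences, we may assume this holds almost surely. Then, for all $u_N,v_N\in K_N$ with $u_N/N\to u$ and $v_N/N\to v$,
\begin{equation}\label{lower}
\liminf T(u_N,v_N)/N\ge D_\mu(u,v),
\end{equation}
and the same holds along every subsequence. Indeed, suppose $T(u_N,v_N)/N\to t<\infty$ along a subsequence. The rescaled geodesics have bounded length, so a further subsequence converges uniformly to a curve in $K$. Every polygon inscribed in this curve has $\mu$-length at most $t$.

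By Theorem~\ref{diam} and Fatou's lemma, the $T$-diameter of $K_N$ is $O(N)$ along a random subsequence. So $D_\mu$ is bounded on $K\times K$. Given $\eta$, Proposition~\ref{close} provides $\e$ such that, with probability at least $1-\eta$, the event in that proposition fails for infinitely many $N$. In that case \eqref{lower} gives $D_\mu(u,v)\le A\eta$ whenever $|u-v|<\e$. Thus $D_\mu$ is almost surely continuous. By compactness, \eqref{lower} is then uniform in $u$ and $v$.

\subsection{Upper bound for Theorem~\ref{main}}

\noindent{\bf Outline of the proof.} By Proposition~\ref{close} and the continuity of $D_\mu$, it is enough to treat the pairs in a finite net of $K$. It therefore suffices to prove the following.

\begin{prop}\label{upper}
Let $\gamma$ be a rectifiable curve in $K$ from $u$ to $v$, chosen measurably from $K$. Let $u_N,v_N\in K_N$ satisfy $u_N/N\to u$ and $v_N/N\to v$. Then $(T(u_N,v_N)/N-\len_\mu(\gamma))^+\to0$ in probability.
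\end{prop}

A rectifiable curve is nearly straight in most small boxes. A box with few strands is unlikely to contain a nearly straight crossing, and a box with many strands contains highways. To make this precise, we use two definitions, in which $\theta$ is a small power of $1/2$ and $C_1=C_1(A)$ is a large constant.

\begin{itemize}
\item A site $y$ is \emph{$\e$-blocked} if $\omega_y\cap\La(y,3r)$ has no connected subset of diameter at least $r/2$ lying within $\e r$ of a line.
\item A site $y$ is \emph{$\theta$-fast} if $\omega_y$ contains circuits $\cC_w\subset\La(w,4\theta r)$ surrounding $\Lb(w,\theta r)$, one for each $w\in\theta r\Z^2\cap\Lb(y,3r)$, such that
\[
T_{\omega_y\cap\La(y,8r)}(x,x')\le\mu(w-w')+C_1\theta r\qquad\text{for all }x\in\cC_w,\ x'\in\cC_{w'} .
\]
\end{itemize}

\begin{prop}\label{dich}
For all $\theta$ and $p>0$ there is $\e>0$ such that, for all large $r$,
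\[
\P^*(y\text{ is neither $\theta$-fast nor $\e$-blocked})\le p .
\]
\end{prop}

The curve $\gamma$ depends on the configuration. We handle this by bounding the effect of exceptional sites simultaneously for all curves of bounded length.

\subsubsection{Proof of Proposition~\ref{dich}}

\begin{lemma}\label{line}
Let $\psi=1+\varphi^{\La_{32r}}$. Consider the event that $\{\psi\ne0\}\cap\La_{3r}$ has a connected subset of diameter at least $r/2$ within $\e r$ of a line. Its probability tends to zero as $r\to\infty$ and then $\e\to0$.
\end{lemma}
\begin{proof}
There is a family of $O(\e^{-4})$ segments in $[-4r,4r]^2$, of length at least $r/4$, such that any such subset passes within $5\e r$ of every point of one of them. Fix a segment, and put $t=\log(1/\e)$ and $\rho=\lceil6\e r\rceil$. We round points of the segment to vertices. It suffices to show that, outside probability $o(\e^4)$, the segment has points $w,w'$ for which $X(w,\rho;\psi)$ and $X(w',\rho;-\psi)$ are finite. The subset would then meet both a positive and a negative circuit, which is impossible.

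Let $s=\lceil\sqrt\e\,r\rceil$. Place $m\asymp\e^{-1/2}$ disjoint, equally spaced boxes $\La(v_i,8s)$ along the segment. Decompose the field into independent GFFs $\varphi_i$ in these boxes and a part $h$ harmonic in each of them. Let $H_i=\sup_{\Lb(v_i,4s)}|h|$. By Lemma~\ref{harm}, $\E H_i\le C\sqrt t$. The average $m^{-1}\sum H_i$ is a supremum of Gaussian variables $m^{-1}\sum\pm h(x_i)$, each of variance at most
\[
Cm^{-2}\Big(mt+\sum_{i\ne k}\log\frac{Cm}{|i-k|}\Big)\le C .
\]
By Gaussian concentration, the average is at most $t^{3/4}$ except with probability $e^{-ct^{3/2}}$. In that case at least half the boxes have $H_i\le2t^{3/4}$.

In such a box, take order $\e^{-1/4}$ points $w$ of the segment in $\La(v_i,s)$, spaced $\e^{3/4}r$ apart. Decompose $\varphi_i$ into GFFs in the boxes $\La(w,8\rho)$ and a part $h'$ harmonic in them. The values $h'(w)$ have variance at most $Ct$, and their differences have variance at least $ct$. By Sudakov's inequality and concentration, $\max_wh'(w)\ge ct$ with probability tending to one. Also $h'(x)-h'(w)$ has bounded variance for $x\in\La(w,6\rho)$. By Lemma~\ref{harm}, with probability tending to one, $h'$ oscillates by at most $t^{3/4}$ on every $\La(w,4\rho)$.

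For the maximizing $w$, we thus have $\psi\ge c't+\varphi^{\La(w,8\rho)}$ on $\La(w,4\rho)$. Lemma~\ref{circuit} then gives a positive circuit with probability tending to one. A negative circuit is found in the same way. Given $h$, each of these boxes therefore succeeds independently with probability at least $1/2$. The total failure probability is at most $e^{-ct^{3/2}}+2^{-m/2}=o(\e^4)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{dich}]
First consider the field $a+\varphi^{\La(y,32r)}$. Apply Corollary~\ref{ring} at scale $\theta r$ around each $w$, and apply Proposition~\ref{highway} to each pair with $|w-w'|>5\theta r$. Each highway meets the circuits at both of its ends. Closer pairs can be joined through a third point at distance $O(\theta r)$. Recall that $Z_4$ is bounded. So we can fix $a$ such that, for large $r$, the configuration is $\theta$-fast with probability at least $1-p/2$.

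Being fast is an increasing event in $\omega_y$. By \eqref{core}, each strand independently supplies a sample from $Q$ with probability at least $c$. If $n_y$ exceeds some $n_*=n_*(a,p)$, these samples outnumber the Poisson variable in \eqref{model} with probability at least $1-p/2$. Hence $\P^*(y\text{ is $\theta$-fast})\ge1-p$ when $n_y>n_*$.

If $n_y\le n_*$, then by \eqref{core} the law of $\omega_y$ has density at most $C(n_*)$ with respect to the configuration in \eqref{model} with $a=1$. By Lemma~\ref{line}, for small $\e$ the site is $\e$-blocked with probability at least $1-p$.
\end{proof}

\subsubsection{Proof of Proposition~\ref{upper}}

For a curve $\gamma$, let $I(\gamma)$ be the set of sites within $10r$ of $N\gamma$.

\begin{lemma}\label{animal}
Mark sites independently, each with probability at most $p$. With probability at least $1-\delta$, every curve $\gamma$ of length at most $L$ has at most $C(L\sqrt p/\delta+\log(1/\delta))$ marked sites in $I(\gamma)$.
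\end{lemma}
\begin{proof}
Tile $r\Z^2$ by square blocks with $\lceil p^{-1/2}\rceil$ points per side. The set $I(\gamma)$ is covered by a connected family of $k=\lceil C(L\sqrt p/\delta+1)\rceil$ blocks. There are at most $C^k\delta^{-2}$ such families. The number $M$ of marks in any one of them satisfies $\E e^M\le e^{Ck}$. Apply Markov's inequality and a union bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{upper}]
Fix $L\ge1$ such that $\gamma$ has length at most $L$ with probability close to one. Fix $\theta$, $p$ and a large power of two $\kappa$, and take $\e$ from Proposition~\ref{dich}. Call a site \emph{bad} if it is neither $\theta$-fast nor $\e$-blocked. We let $N\to\infty$ and then $\delta\to0$. Apart from the restriction on the length of $\gamma$, all events used below have probability tending to one in this limit.

Apply Lemma~\ref{animal} under $\P^*$ in each residue class. We get
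\begin{equation}\label{fewbad}
\#\{y\in I(\gamma):y\text{ is bad}\}\le C\big(L\sqrt p/\delta+\log(1/\delta)\big).
\end{equation}
Apply it also to the events $\{X_y>2^lr\}$ for $\kappa\le2^l\le\delta^{-1/2}$. These have conditional probability at most $C2^{-4l}$, by Lemma~\ref{tail}. Summing over $l$, and using the second part of that lemma, gives
\begin{equation}\label{heavy}
\sum_{y\in I(\gamma)}X_y\one_{\{X_y>\kappa r\}}\le CN\big(L/\kappa+\delta^{1/2}\log(1/\delta)\big).
\end{equation}

By Proposition~\ref{close}, there are paths $P=P_N$ in $K_N$ from $u_N$ to $v_N$ such that $P/N\to\gamma$ uniformly, in probability. To construct them, approximate closely spaced points of $\gamma$ by points of $K_N/N$, and join these by geodesics. Put
\[
F(x)=T(x,v_N),\qquad m(t)=\min_{s\le t}F(P(s)).
\]
The function $m$ decreases continuously from $T(u_N,v_N)$ to zero. We bound its total decrease.

First, the decrease while $P$ is in a cell $B_y$ is at most the Lebesgue measure of $F(K_N\cap B_y)$. By \eqref{cover}, this is at most $AX_y^0$. Now suppose a circuit $\cC\subset K_N$ surrounds $P(t)$ but neither $u_N$ nor $v_N$. Then $P$ has already crossed $\cC$, and a geodesic from $P(t)$ to $v_N$ must cross it too. So
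\begin{equation}\label{sandwich}
m(t)\le\max_\cC F,\qquad F(P(t))\ge\min_\cC F .
\end{equation}
Consequently, if $u_N,v_N\notin\La(y,2r)$, the decrease while $P$ is in $B_y$ is at most $AX_y$.

Cut $\gamma$ at times $t_k$, where $t_0$ is the initial time and $t_{k+1}$ is the first time after $t_k$ with $|\gamma(t)-\gamma(t_k)|=\delta$. There are at most $L/\delta+1$ arcs. Call an arc \emph{crooked} if it is the last one, or if it does not stay within $\e\delta/2$ of a line. The Euclidean length of a crooked arc, other than the last, exceeds that of its chord by at least $c\e^2\delta$. The lengths of the inscribed polygons converge to the length of $\gamma$. So the number of crooked arcs is $o(1/\delta)$.

Let $y_k$ be the site with $N\gamma(t_k)\in B_{y_k}$. Call the $k$-th arc \emph{regular} if it is not crooked, $y_k$ is not bad, and $u_N,v_N\notin\La(y_k,6r)$. For a regular arc, the path $P[t_k,t_{k+1}]$ shows that $y_k$ is not $\e$-blocked. Hence $y_k$ is $\theta$-fast. For $t\in[t_k,t_{k+1}]$, apply \eqref{sandwich} to circuits $\cC_w$ and $\cC_{w'}$ around $P(t_k)$ and $P(t)$. This gives $m(t_k)-F(P(t))\le\mu(w-w')+C_1\theta r$, and therefore
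\[
m(t_k)-m(t_{k+1})\le N\len_\mu(\gamma[t_k,t_{k+1}])+C\theta r .
\]

The rest of the decrease occurs in cells within $Cr$ of an endpoint, of a crooked arc, or of a bad site of $I(\gamma)$. The cells near the endpoints contribute at most $C\delta^{1/2}N$, by Lemma~\ref{tail}. Every other such cell contributes at most $A\kappa r+AX_y\one_{\{X_y>\kappa r\}}$. Using \eqref{fewbad} and \eqref{heavy}, we obtain
\[
T(u_N,v_N)/N\le\len_\mu(\gamma)+CL\big(\theta+\kappa\sqrt p+1/\kappa\big)+o(1).
\]
Take $\theta$ small, $\kappa$ large, and then $p$ small. This proves the proposition, and with it Theorem~\ref{main}.
\end{proof}

\begin{remark}\label{norm}
Take $r=N/128$. For any fixed $n_*$, the origin has more than $n_*$ strands with probability bounded below. By the proof of Proposition~\ref{dich}, it is therefore $\theta$-fast with probability bounded below. Fix $x$ with $|x|=1/128$ and pass to the limit. For every $\theta$, with positive probability some $K_i$ contains points $u,v$ with $|u-v-x|\le C\theta$ and $D_\mu(u,v)\le\mu(x)+C\theta$. On the other hand, $D_\mu(u,v)\ge\mu(u-v)$ always. So the law of the limit in Theorem~\ref{main} determines $\mu$.
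\end{remark}

\end{document}
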